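# The interaction of monomers with a free boundary in an interacting dimer system

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the six-vertex model with weights $1,1,c$, where $\sqrt2<c<2$, on a half-cylinder with a free boundary. This is a system of interacting dimers. We prove that the correlation of a neutral collection of monomers is asymptotic to the square root of the bulk correlation of these monomers together with their oppositely charged mirror images. Each monomer is attracted to the boundary with exponent $\frac1\pi\arcsin\frac c2$. We also show that the arrows fluctuate like a Neumann free field around the electrostatic field of the charges and their images. Thus a free boundary remains a perfect conductor when the dimers are no longer free fermions.

## 1. Introduction

Fisher and Stephenson [16] asked how monomers interact through the dimers surrounding them. Ciucu (see [7]) found that gaps behave like charges in two dimensional electrostatics; for monomers on the square lattice see also Dubédat [11]. Ciucu and Krattenthaler [9] added conductors to this picture. They computed the correlation of one triangular gap of side two with a free boundary in lozenge tilings, and found the attraction predicted by the method of images. Further arrangements were treated by Ciucu [8] and Gilmore [18]. Berestycki, Lis and Qian [5] obtained the Neumann free field from dimers with a free boundary.

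All of this work rests on determinants or Pfaffians. If electrostatics is the real explanation, it should survive an interaction between the dimers, with a change only in the strength of the force. Physicists expect this [26][1].

For interacting systems, the rigorous results closest to ours concern the height function. Its convergence to the free field in the plane was proved for weak interactions in [19] and for $\sqrt3\le c\le2$ in [14]; the preprint [27] treats $0<c\le2$. Dirichlet boundary conditions are treated in [2]. These results involve neither monomers nor a free boundary.

In this paper we prove the method of images for any number of monomers, over a whole interval of interaction strengths. The mechanism is an exact duality: Baxter's matrix $Q$ turns a flat boundary into a free one, and in the scaling limit it changes the sign of one of the two chiral halves of the field.

## 2. Set-up and results

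Let $L$ be even. Our lattice has vertices $(x,y+\frac12)$, with $x\in\mathbb Z/L\mathbb Z$ and $y=0,1,\dots$. The vertical edges with midpoints $(x,y)$ form *row* $y$. Those of row $0$ stick out of the boundary.

A configuration orients the edges so that two arrows enter each vertex. A vertex has weight $c$ if these two arrows are collinear, and weight $1$ otherwise. Each pair of edges $(2i-1,0),(2i,0)$ with equal arrows has weight $w$. The boundary is *free* if $w>0$, the case $w=1$ being the unweighted one, and *flat* if $w=0$.

A *monomer* of charge $+1$ (respectively $-1$) is a vertical edge whose two halves point away from (respectively towards) its midpoint.

*Remark 1.* The midpoints of the edges form a square lattice, in which each vertex marks a face. Given a dimer covering, direct each vertical edge towards the marked face containing its dimer, and each horizontal edge away from it. This identifies our model with dimers in which a marked face containing two dimers has weight $c^2/2$. For $w=1$, dimers protrude freely across the boundary. Charge $-1$ is an uncovered site, and charge $+1$ a doubly covered one.

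Fix signs $q_1,\dots,q_n$ with $\sum q_i=0$, and points $z_i=x_i+\mathrm iy_i\in\mathbb C/2\pi\mathbb Z$ with $0<y_1<\dots<y_n$. Place a monomer of charge $q_i$ at $\frac L{2\pi}z_i+o(L)$. Cut the cylinder at row $M$, and let the arrows alternate there. The *correlation* is
$$\omega_w=\lim_{M\to\infty}\frac{\text{partition function with the monomers}}{\text{partition function without them}}.$$
The bulk correlation $\omega_b$ is defined in the same way on the two-sided cylinder, with alternating arrows at both ends. Put
$$\gamma=\frac1\pi\arcsin\frac c2,\qquad d(z,z')=\Big|2\sin\frac{z-z'}2\Big|.$$
Throughout we assume $\sqrt2<c<2$, so that $\frac14<\gamma<\frac12$.

**Theorem 1.** *There are numbers $A_L>0$, depending only on $c$ and $L$, with $A_{L'}/A_L\to\lambda^{-\gamma}$ whenever $L'/L\to\lambda>0$, such that for every $w>0$, as $L\to\infty$,*
$$\omega_w\sim A_L^n\prod_{i<j}d(z_i,z_j)^{2\gamma q_iq_j}\prod_{i,j=1}^n d(z_i,\bar z_j)^{-\gamma q_iq_j}.\tag{2.1}$$
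*Moreover $\omega_w\sim\sqrt{\omega_b}$, where $\omega_b$ is the bulk correlation of the charges $q_i$ at $z_i$ and $-q_i$ at $\bar z_i$.*

*Remark 2.* As $y_1\to0$, the product in (2.1) grows like $y_1^{-\gamma}$. A tight group of total charge $q$ is attracted with exponent $\gamma q^2$. At the free fermion value $\gamma=\frac14$, with $q=2$, this is the law $1/r$ of [9].

Write $s_e=\pm\frac12$ for an arrow pointing up or down. For a smooth $2\pi$-periodic function $f$, let $S_y(f)=\sum_xf(2\pi x/L)\,s_{(x,\lfloor Ly/2\pi\rfloor)}$.

**Theorem 2.** *Let $0<w\le1$ and $n\ge0$. In the presence of the monomers, the variables $S_y(f)$, with $y>0$ and $y\ne y_i$, converge jointly in law to a Gaussian family. The limit of $S_y(e^{\mathrm ikx})$ has mean*
$$\frac12\sum_iq_ie^{\mathrm ikx_i}\Big(\operatorname{sgn}(y-y_i)e^{-|k||y-y_i|}-e^{-|k|(y+y_i)}\Big),\tag{2.2}$$
*and its covariance with that of $S_{y'}(e^{\mathrm ilx})$ is*
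$$\delta_{k,-l}\,\frac{|k|}{4\gamma}\Big(e^{-|k||y-y'|}+e^{-|k|(y+y')}\Big).\tag{2.3}$$

*Remark 3.* Expression (2.2) is the vertical component of the electric field of the charges and their images. For $n=0$, (2.3) says that the height function minus its row averages converges to the Neumann free field minus its row averages. The variance multiplier is $1/(\pi\gamma)$, as in the plane.

*Remark 4.* We do not prove that $L^\gamma A_L$ converges. Nor do we treat $c\le\sqrt2$, non-neutral collections, or monomers at equal heights.

The duality is proved in Section 3. To use it we need the scaling limit of the transfer matrix (Sections 4 and 5), of a monomer (Section 6), and of the flat boundary (Section 7). The statements there are the expected ones, and we prove them in the form we need. Section 8 combines them. The letters $C$ and $\epsilon$ denote positive constants independent of $L$, and $L$ is always large.

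## 3. An exact duality between flat and free boundaries

Let $\eta=2\pi\gamma$ and $\mu=\pi-\eta\in(0,\frac\pi2)$. The states of a row span $\mathcal H=(\mathbb C^2)^{\otimes L}$, with spin operators $S_x^z,S_x^\pm$. *Sector* $m$ is the subspace where $\sum S^z_x=m$, and $\Pi$ is the projection onto sector $0$. The boundary is the vector
$$F_w=(\uparrow\downarrow+\downarrow\uparrow+w\uparrow\uparrow+w\downarrow\downarrow)^{\otimes L/2},\qquad D=F_0.$$

Let $R(u)$ act as $\sin(u+\eta)$ on $\uparrow\uparrow,\downarrow\downarrow$, and as $\left(\begin{smallmatrix}\sin u&\sin\eta\\ \sin\eta&\sin u\end{smallmatrix}\right)$ on $\uparrow\downarrow,\downarrow\uparrow$. Regard $\mathcal M(u)=R_{0L}(u)\cdots R_{01}(u)$ as a $2\times2$ matrix in the auxiliary space $0$, and put
$$\mathbf T=\mathcal M_{++}+\mathcal M_{--},\qquad\Sigma=\mathcal M_{++}-\mathcal M_{--}.$$
We recall some standard facts [4]. The $\mathbf T(u)$ commute, and $\mathbf T(u)^*=\mathbf T(\mu-\bar u)$. Up to scalars, $\mathbf T(0)$ is the translation and $\mathbf T(\mu/2)$ is the transfer matrix of our model.

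For imaginary $u$, the matrix $R(u)/|\sin(u+\eta)|$ is unitary. Hence the entries of $\mathcal M(u)$ have norm at most $|\sin(u+\eta)|^L$. By the Yang–Baxter relation, $\mathcal M_{\pm\pm}(u)$ commutes with $\mathcal M_{\pm\pm}(u')$, while $[\mathcal M_{++}(u),\mathcal M_{--}(u')]$ is $\sin\eta/\sin(u-u')$ times a difference of two products of off-diagonal entries. So for imaginary $u,u'$,
$$\|[\Sigma(u),\mathbf T(u')]\|\le\frac{4\,|\sin(u+\eta)\sin(u'+\eta)|^L}{|\sin(u-u')|}.\tag{3.1}$$

For $\sigma,\tau\in\{\pm1\}^L$, define
$$Q(v)_{\sigma\tau}=\exp\Big(\frac{\mathrm i}2\sum_j\sigma_j\Big(\eta\sum_{k<j}\tau_k+\big(\tfrac\eta2+v\big)\tau_j\Big)\Big),\qquad Q_0=\Pi Q\Pi.$$
The matrix $Q_0$ is Baxter's [3], [4, Ch. 9]. It commutes with every $\mathbf T(u)$ and satisfies
$$\mathbf T(v-\tfrac\eta2)Q_0(v)=\sin^L(v+\tfrac\eta2)Q_0(v-\eta)+\sin^L(v-\tfrac\eta2)Q_0(v+\eta).\tag{3.2}$$

**Theorem 3.** *Let $v=\frac\mu2+\mathrm is$ with $-1\le s\le1$.*

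(a) *$Q(v)D=(2\cos v)^{L/2}F_w$, where $w=\sin(\mu/2)/\cos v$.*

(b) *$(2\cosh s)^{-L/2}Q(v)$ is unitary.*

(c) *For imaginary $u$, we have $\|Q_0\Sigma(u)\mp\Sigma(u)Q_0\|\le Ce^{\mp\operatorname{Im}u}\,\|Q\|\,|\sin(u+\eta)|^L$.*

*Proof.* (a) In $D$ we have $\tau_{2i-1}+\tau_{2i}=0$, so $QD$ is a product over pairs. Equal arrows get the amplitude $2\cos(\eta/2)$, and opposite arrows get $2\cos v$.

(b) Each column of $Q$ is a tensor product of vectors of squared norm $2\cosh s$. Since $\operatorname{Re}(\frac\eta2+v)=\frac\pi2$, two columns have orthogonal factors at the first site where their labels differ. (Bases of this kind appear in [28].)

(c) Give each site its own parameter $v_j$, and let $\check R$ be $R$ followed by the exchange of the two factors. On two sites,
$$\check R(u)Q(v-u,v)=Q(v,v-u)\check R(u).$$
This is a case of the vertex–face relation of [3]. Each entry is either trivial or reduces to $\sin(u+\eta)=e^{\mp\mathrm iu}\sin\eta+e^{\pm\mathrm i\eta}\sin u$. The identity also holds for two neighbors in a longer chain, because they are coupled to the other sites only through their total spins.

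Use it to move a site with parameter $v-u$ across the chain. Take the incoming auxiliary spin to be $\alpha$ and the outgoing one to be $\beta$, and project on both sides onto sector $0$. With $z=e^{\mathrm i(\eta/2+v-u)/2}$ we get
$$z^{\alpha\beta}\big(\mathcal M_{\beta\beta}Q_0-Q_0\mathcal M_{\alpha\alpha}\big)=z^{-\alpha\beta}e^{\mathrm i\eta\alpha\beta}\,\Pi\big(Q\mathcal M_{-\alpha,\alpha}-\mathcal M_{\beta,-\beta}Q\big)\Pi .$$
Since $|z|^2=e^{\operatorname{Im}u-s}$, the choices $\alpha=\pm\beta$ give the two estimates. $\square$

## 4. The eigenvalues of the transfer matrix

The partition function per site is (see [4, Ch. 8], and [13, Theorem 1] for a proof)
$$\kappa(u)=\sin(u+\eta)\exp\int_{\mathbb R}\frac{\sinh(\eta k)\sinh(2uk)}{2k\sinh(\pi k)\cosh(\mu k)}\,dk=\kappa(\mu-u).$$
It is analytic and nonzero for $0\le\operatorname{Re}u\le\mu$, where $|\kappa(u)|\asymp e^{|\operatorname{Im}u|}$. For imaginary $u$ we have $|\kappa(u)|=|\sin(u+\eta)|$. Put
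$$T(u)=\kappa(u)^{-L}\mathbf T(u),\qquad T=T(\mu/2),\qquad H=-\frac{L\mu}{2\pi^2}T(0)^{-1}T'(0).$$
Up to an additive constant, $H$ is a fixed positive multiple of
$$L\sum_x\big(-S^x_xS^x_{x+1}-S^y_xS^y_{x+1}+\cos\mu\,S^z_xS^z_{x+1}\big).$$

Let $\psi_m$ be the positive unit Perron vector of $T$ in sector $m$, with eigenvalue $t_m$. It is also the ground state of $H$ in that sector. For even $M$ let $Z(L,M)=\operatorname{Tr}T^M$. Rotating the lattice gives $Z(L,M)=Z(M,L)$. Thus $Z(kL,M)\le Z(L,M)^k$, and so $t_0\ge1$ by the definition of $\kappa$.

**Lemma 4.** (a) *The sequence $t_m$ is even and log-concave. Every other eigenvalue in sector $m$ has modulus at most $\sqrt{t_{m-1}t_{m+1}}$.*

(b) *$|\langle\psi_0,S_0^zT^rS_0^z\psi_0\rangle|\le\langle\psi_0,S_0^-T^rS_0^+\psi_0\rangle$.*

(c) *The functions $(\omega_w/\omega_1)^{\pm1}$ are analytic in $\operatorname{Re}w>0$ and locally bounded there, uniformly in $L$.*

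*Proof.* Call a polynomial *stable* if it is zero or has no zeros when all variables have positive real part. Stability is preserved by products, limits, differentiation, identifying variables, and setting a variable to $0$. A quadratic form with nonnegative coefficients is stable if and only if it has at most one positive eigenvalue [6]. In particular, a stable form $\sum_{1\le i<j\le4}p_{ij}z_iz_j$ with $p_{ij}\ge0$ has nonpositive determinant. By Heron's formula this says that
$$\sqrt{p_{12}p_{34}},\ \sqrt{p_{13}p_{24}},\ \sqrt{p_{14}p_{23}}\ \text{ satisfy the triangle inequality.}\tag{4.1}$$

Record the incoming arrows at a vertex by the form $(z_N+z_S)(z_E+z_W)+c(z_Nz_S+z_Ez_W)$. Its eigenvalues are proportional to $c+2,c-2,-c,-c$, so it is stable. Two half-edges are joined by identifying their variables and taking the linear coefficient. An arrow is fixed by taking a coefficient. Hence every piece of lattice with loose half-edges has a stable polynomial, and so does $\psi_0$, by a limit.

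(a) Take $T^r$, with one variable for its top and one for its bottom. The resulting homogeneous polynomial has real roots, so its coefficients are log-concave. Letting $r\to\infty$ gives the first claim, evenness being due to arrow reversal.

Now let $K=T^r$ with $r$ even, and let $A,B$ be sets of up arrows differing by one exchange. By (4.1),
$$\sqrt{K_{AA}K_{BB}}-K_{AB}\le\sqrt{K_{A\cup B,A\cup B}K_{A\cap B,A\cap B}}\le(t_{m-1}t_{m+1})^{r/2}.$$
If $\phi\perp\psi_m$ is a unit eigenvector with eigenvalue $t$, the Cauchy–Binet formula gives
$$K_{AA}K_{BB}-K_{AB}^2\ge(t_mt)^r|\psi_m(A)\phi(B)-\psi_m(B)\phi(A)|^2.$$
The last factor is nonzero for some $A,B$. Let $r\to\infty$.

(b) Cut the two edges, and use (4.1) and arrow reversal.

(c) The polynomials $w(1+z_1z_2)+z_1+z_2$, $z_1+z_2+z$ and $z_1+z_2+zz_1z_2$ are stable. The first describes a boundary pair. The others describe an edge which may be a monomer, with weight $z$.

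Let $Z_k(w)$ be the partition function with the first $k$ monomers and top state $\psi_0$. It is positive at $w=1$, and $Z_{k-1}+zZ_k$ is stable. So $Z_k/Z_{k-1}$ is analytic with nonnegative real part for $\operatorname{Re}w>0$. Apply the Schwarz lemma to each of these $n$ ratios. $\square$

For a joint eigenvector of the $T(u)$, write the eigenvalue as $f(\zeta)$, where $\zeta=e^{\mathrm i\pi u/\mu}$ lies in the closed upper half-plane. Let $E$ be its eigenvalue for $H$, and put $\nu=1+L\log^+(1/|f(\mathrm i)|)$.

**Lemma 5.** (a) *We have $\epsilon\min(\nu,L)-C\le E\le C\nu^2$.*

(b) *If $\nu\le\epsilon L$, there are $\varsigma=\pm1$ and real $p,\bar p=O(\nu)$ such that, with errors $O(\nu^2/L^2)$,*
$$f(\mathrm i)=\varsigma e^{-2\pi(p+\bar p)/L},\qquad f(1)=\varsigma e^{2\pi\mathrm i(p-\bar p)/L},\qquad E/L=(p+\bar p)/L.$$

(c) *If two sequences of eigenvalues $f,g$ with bounded $\nu$ have different limits of $(\varsigma,p)$, then $|f(\zeta_L)-g(\zeta_L)|\ge\epsilon$ for some positive $\zeta_L\to\infty$. The same holds for $(\varsigma,\bar p)$, with $\zeta_L\to0$.*

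*Proof.* The function $f$ is bounded, and $|f|\le2$ on $\mathbb R$, hence everywhere. The fusion relation [21] reads
$$\mathbf T(u)\mathbf T(u+\mu)=(\sin(u+\eta)\sin(u-\eta))^L+\sin^Lu\;\mathbf T_2(u).$$
Here $\mathbf T_2$ has a three dimensional auxiliary space. Its $R$-matrix consists of scalars $\sin(u+\eta)$ and blocks $\left(\begin{smallmatrix}\sin u&\delta\\ \delta&\sin(u-\eta)\end{smallmatrix}\right)$, where $\delta=\sin\eta\sqrt{2\cos\eta}$ is imaginary. For $\operatorname{Re}u=-\mu/2$, this $R$-matrix is $|\sin(u+\eta)|$ times a unitary.

Let $Y(u)$ be the ratio of the second term on the right to the first, evaluated on our eigenvector. Then $|Y|\le3$ on that line, and also on $\operatorname{Re}u=\mu/2$, because $Y(-\bar u)=\overline{Y(u)}$. As $Y$ is bounded between these lines and vanishes to order $L$ at $0$,
$$|Y|\le3\,|(1-\zeta)/(1+\zeta)|^L\qquad(\operatorname{Re}\zeta>0).\tag{4.2}$$
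For $\zeta>0$ we have $|f(\pm\zeta)|^2=1+Y$. At a zero of $f$ with $\operatorname{Re}\zeta>0$ we have $Y=-1$, and the zeros are symmetric about the imaginary axis.

The function $f$ has finitely many zeros $\zeta_j$, and $|f|$ decays at most like a power at $0$ and $\infty$. So it is a Blaschke product times an outer function, and
$$\frac{f'(\zeta)}{f(\zeta)}=\mathrm i\int\frac{dm(\xi)}{(\zeta-\xi)(\zeta-\bar\xi)},\qquad m=\sum_j2\operatorname{Im}\zeta_j\,\delta_{\zeta_j}-\frac1\pi\log|f(x)|\,dx.\tag{4.3}$$
Let $m_0=m/(1+|\xi|^2)$. By (4.2), its negative part has mass $O(1/L)$. Moreover
$$-\log|f(\mathrm i)|=m_0(\mathbb R)+\sum_j\operatorname{artanh}\frac{2\operatorname{Im}\zeta_j}{1+|\zeta_j|^2},\qquad E=\frac L{2\pi}\int\frac{dm(\xi)}{|1-\xi|^2}.$$
Together with (4.2), these give the lower bound in (a), and show that $m_0$ has total variation $O(\nu/L)$.

Let $\nu\le\epsilon L$. No zero satisfies $C\nu/L<|\zeta_j|<L/C\nu$. Within angle $\pi/4$ of the real axis this follows from (4.2), and elsewhere from the bound on $m_0$. Using (4.2) again,
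$$\int\min(|\xi|,|\xi|^{-1})\,d|m_0|=O(\nu^2/L^2).$$
Put $p=\frac L{2\pi}\int_{|\xi|>1}|\xi|^{-2}dm$ and $\bar p=\frac L{2\pi}\int_{|\xi|<1}dm$. Expand the kernel in (4.3) and integrate, using $|f(1)|=1$ and $f(\mathrm i)\in\mathbb R$. This gives
$$f(\zeta)=\varsigma\exp\Big(\frac{2\pi\mathrm i}L\big(p\zeta-\bar p\zeta^{-1}\big)+O\Big(\frac{\nu^2}{L^2}\big(|\zeta|^2+|\zeta|^{-2}\big)\Big)\Big)$$
on the unit semicircle, and on the imaginary axis for $2C\nu/L\le|\zeta|\le L/2C\nu$. The expansion of (4.3) at $\zeta=1$ gives $E$. This proves (b). The upper bound in (a) follows from (b) and $\|H\|\le CL^2$.

For (c), the expansion shows that $|f-g|\ge\epsilon$ at $\mathrm i\epsilon'L$, for a small fixed $\epsilon'$. By the two-constants theorem, $f-g$ cannot tend to $0$ uniformly on $[L,2L]$. The other case is symmetric. $\square$

**Lemma 6.** *For fixed $m$, the energy $E$ of $\psi_m$ tends to $\gamma m^2-\frac1{12}$. If $Q_0\psi_0=q(v)\psi_0$, then $|q(v)|\ge\epsilon\|Q(v)\|$ for $v$ as in Theorem 3.*

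*Proof.* The first part is a real-variable version of the computations in [22][10]. Let $m\ge0$, $n=L/2-m$, and $\phi_\alpha(\lambda)=2\arctan(\tanh\lambda\cot\alpha)$. Yang and Yang [29] proved that $\psi_m$ is the Bethe vector of real roots $\lambda_1<\dots<\lambda_n$ satisfying
$$\Xi(\lambda_j)=2\pi\big(j-\tfrac{n+1}2\big),\qquad\text{where }\ \Xi(\lambda)=L\phi_{\mu/2}(\lambda)-\sum_k\phi_\mu(\lambda-\lambda_k).$$
Its energy is $\text{const}\cdot L^2-\frac{L\mu}{2\pi^2}\sum\phi'_{\mu/2}(\lambda_j)$.

The function $\Theta(\lambda)=\Xi(\lambda)+\pi n-2\pi\#\{j:\lambda_j<\lambda\}$ jumps from $\pi$ to $-\pi$ at each root, and $\Theta(\pm\infty)=\pm2m\eta$. Fourier transformation gives
$$\Xi'=L\varrho+G'*\Theta,\qquad E=\text{const}\cdot L^2+\frac L{4\pi^2}\int\chi\varrho\,\Theta,\tag{4.4}$$
where
$$\varrho=\frac\pi{\mu\cosh(\pi\lambda/\mu)},\qquad\chi=\tanh\frac{\pi\lambda}\mu,\qquad\hat G(k)=\frac{\sinh((\pi-2\mu)k/2)}{2\sinh(\eta k/2)\cosh(\mu k/2)}.$$
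Since $\hat G$ is a product of positive definite functions, $G\ge0$. Also $\int G=1-\frac\pi{2\eta}<\frac12$.

Between jumps, $\Theta-G*\Theta$ increases. So $\|\Theta\|_\infty\le\max(\pi,2m\eta)+2\|\Theta\|_\infty\int G$, and $\Theta$ is bounded uniformly in $L$. By (4.4), $\Theta\to0$ and $\Theta^2\to\pi^2/3$ weakly.

Substitute $L\varrho=\Xi'-G'*\Theta$ in the formula for $E$. As $\Theta^2$ is continuous,
$$\int\chi\Theta\,\Xi'=(2m\eta)^2-\tfrac12\int\chi'\Theta^2\to(2m\eta)^2-\tfrac{\pi^2}3.$$
Truncating the other integral and antisymmetrizing, we get
$$\int\chi\Theta\,(G'*\Theta)=(2m\eta)^2\!\int G+\tfrac12\iint(\chi(x)-\chi(y))G'(x-y)\Theta(x)\Theta(y),$$
and the last term tends to $0$. Hence $E=\text{const}\cdot L^2+\gamma m^2-\frac1{12}+o(1)$. The constant does not depend on $m$, and it vanishes by $t_0\ge1$ and Lemma 5(a).

Now let $m=0$. Both $q$ and $\tilde q(v)=\prod2\cos(v-\mathrm i\lambda_j)$ solve (3.2) on $\psi_0$. Therefore
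$$q(v+\tfrac\eta2)\tilde q(v-\tfrac\eta2)-q(v-\tfrac\eta2)\tilde q(v+\tfrac\eta2)$$
is divisible by $\sin^Lv$. It has trigonometric degree less than $L$, so it vanishes. Thus $q/\tilde q$ has period $\eta$, hence no poles, and is constant. As $v\to\mp\mathrm i\infty$, the matrix $e^{\mp\mathrm iLv/2}Q_0$ tends to the identity and to arrow reversal, respectively. So $q=\pm\tilde q$.

Put $\Lambda(x)=\log(2\cosh2x+2\cos\mu)$. By (4.4) and Poisson's formula for $\log|2\cos v|$ in the strip $|\operatorname{Re}v|\le\mu/2$,
$$\log|q(v)|^2=L\log(2\cosh s)+\frac1{2\pi}\int\Lambda'(\lambda-s)\,(\Theta-G*\Theta)(\lambda)\,d\lambda.$$
Define $\lambda_*>0$ by letting $L\varrho(\lambda_*)$ be a large constant. On $[-\lambda_*,\lambda_*]$, the function $1/\Xi'$ is bounded and has bounded variation. Hence $\int\Theta=\int d(\Theta^2)/2\Xi'$ is bounded over all subintervals, and so is $\int G*\Theta$. As $\Lambda'$ has bounded variation, this range contributes $O(1)$.

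For $\lambda>\lambda_*$ we have $\Lambda'(\lambda-s)>0$ and
$$\Theta-G*\Theta=2\pi\#\{j:\lambda_j>\lambda\}-L\int_\lambda^\infty\varrho.$$
So this range contributes at least $-C$, and so does $\lambda<-\lambda_*$. $\square$

**Corollary 7.** *We have $1\le t_0\le e^{1/L}$, and all other eigenvalues of $T$ have modulus at most $e^{-1/L}$. The numbers $Z(L,M)$ are bounded when $M/L$ stays in a compact subset of $(0,\infty)$.*

*Proof.* The first claim follows from Lemmas 4–6, since $\frac\pi6<1<2\pi(\gamma-\frac1{12})$. It gives $Z(L,M')\le e^{M'/L}+e^{-(M'-M)/L}Z(L,M)$ for $M'\ge M$. Using this in both directions, $Z(L',L')\le C+e^{-1}Z(L,L)$ for $2L\le L'\le3L$. So $Z(L,L)$ is bounded, and the general case follows from the same inequality. $\square$

## 5. The scaling limit of the arrows

From now on we label sites by angles $x\in\frac{2\pi}L\mathbb Z\cap[0,2\pi)$. For $f=\sum\hat f_ke^{\mathrm ikx}$, put
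$$S(f)=\sum_xf(x)S^z_x,\qquad S_k=S(e^{\mathrm ikx}),\qquad U=\exp\Big(\mathrm i\sum_xxS^z_x\Big),\qquad N=H+1.$$
The operator $U$ is the twist of Lieb, Schultz and Mattis [24]. We write $B(t)=e^{\mathrm itH}Be^{-\mathrm itH}$.

**Theorem 8.** *Let $K=1/4\gamma$. Every sequence $L\to\infty$ has a subsequence along which the spaces $\mathcal H$ can be embedded in $\mathcal K=\bigoplus_{m,n\in\mathbb Z}\mathcal F_{m,n}$ so that the following hold.*

(a) *The space $\mathcal F_{m,n}$ is the Fock space, with vacuum $U^n\psi_m$, of two commuting families $a_k,\bar a_k$ $(k\ne0)$. They satisfy $a_k^*=a_{-k}$ and $[a_k,a_l]=Kk\delta_{k,-l}$, and likewise for $\bar a$.*

(b) *The vector $U^n\psi_m$ has energy $\gamma m^2+Kn^2-\frac1{12}$, and $a_k,\bar a_k$ lower the energy by $k$.*

(c) *We have $S_k\to a_k+\bar a_{-k}$ on eigenvectors, and $e^{\mathrm iS(f)}$ ($f$ real and smooth) and $U$ converge strongly. If $2\pi r/L\to t>0$, then $T^r-\varsigma^re^{-tH}\to0$ in trace norm, where $\varsigma=1$ on each $\mathcal F_{m,0}$.*

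*Proof.* **Step 1. Compactness.** Order the joint eigenvectors by energy, and identify them with the standard basis of $\mathcal K=\ell^2$. By Lemma 5 and Corollary 7, the number of states below a given energy is bounded. So we may assume that the labels $m,\varsigma,p,\bar p$ converge, and that $T^r$ converges as stated. By Lemmas 4(a) and 6, $\psi_m$ remains the unique ground state of its sector.

Gaussian domination [15] says that the ground state energy of
$$-\sum(S^x_xS^x_{x+1}+S^y_xS^y_{x+1})+\tfrac12\cos\mu\sum(S^z_x+S^z_{x+1}-h_x)^2$$
is smallest at $h=0$. Taking $h$ of size $1/L$ gives $\|N^{-1/2}S_kN^{-1/2}\|\le C$ for $|k|\le L/4$. Also $\|[S(f),[S(f),H]]\|\le C\|f'\|_\infty^2$. For an eigenvector $\phi$, with $N\phi=N_\phi\phi$, these two bounds imply
$$\|N^{1/2}S_k\phi\|^2\le C(k^2+N_\phi^3).\tag{5.1}$$
Finally, $U^*HU+UHU^*\le2H+C$. So along a subsequence $S(f)\phi$, $U\phi$ and $U^*\phi$ converge in norm.

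The Lieb–Robinson bound [23] shows the following. If $B$ and $B'$ are supported in fixed disjoint closed arcs, then $\|[B(t),B']\|\le e^{-\epsilon L}\|B\|\|B'\|$ for small $|t|$. We call this *locality*.

**Step 2. The oscillators.** The ice rule gives $[S(f),\mathbf T(u)]=\pm\frac12\sum_x(\nabla f)_x\Sigma_x(u)$, where the $\Sigma_x$ are the translates of $\Sigma$. By (3.1) and Lemma 5(c), a limiting matrix element of $S_k$ vanishes unless the two states have the same $(\varsigma,p)$ or the same $(\varsigma,\bar p)$. By momentum conservation, $S_k$ lowers $p-\bar p$ by $k$, after exchanging the names $p$ and $\bar p$ if necessary. Therefore $S_k=a_k+\bar a_{-k}$, where $a_k$ lowers only $p$, and $\bar a_k$ only $\bar p$, by $k$.

Separate the identity $[S_k,S_l]=0$ according to the change of $(p,\bar p)$. All commutators of these operators then vanish, except possibly
$$C_k=[a_k,a_{-k}]=[\bar a_k,\bar a_{-k}]\qquad\text{and}\qquad[a_k,\bar a_{-k}].$$
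The latter occurs in $[S(f)(t),S(g)]$ with coefficient $-2\mathrm i\hat f_k\hat g_k\sin kt$, so it vanishes by locality. Locality also shows that the distribution $\sum kC_ke^{\mathrm ikx}$ is supported at $0$. Its coefficients are even in $k$, vanish at $k=0$, and have matrix elements $O(k^2)$ by (5.1). Hence $C_k=k\mathsf K$.

The operator $\mathsf K$ is nonnegative and commutes with $H$. By its two expressions, it commutes with all $a_l$ and $\bar a_l$. Thus $\mathcal K$ is a sum of Fock modules, on each of which $\mathsf K$ is a number. For real $f$ the limit $S(f)$ is essentially self-adjoint, so $e^{\mathrm iS(f)}$ converges strongly.

**Step 3. $\mathsf K$ is a scalar.** Take the limit simultaneously for rings of lengths $L_i\sim2^iL$, $i\in\mathbb Z$. Consider the torus $L_i\times L_j$, of aspect ratio $\tau=2^{j-i}$. By (5.1) and Lemma 5(a), the values of $S(f)$ on two rows at small macroscopic distance are close in mean square. So the limit laws of averages over rows can be computed in $\mathcal K$. In a module with $\mathsf K=K$ they are Gaussian, with
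$$\langle S_k\text{ at height }t;\ S_{-k}\text{ at height }0\rangle=K|k|\sum_{l\in\mathbb Z}e^{-|k||t+2\pi\tau l|}.\tag{5.2}$$

Let $\chi=\sin x\,\sin(t/\tau)$. By the ice rule, the sum of $s_e\nabla_e\chi$ over the vertical edges is minus the corresponding sum over the horizontal edges. By (5.2), its variance in a module is $\pi K\tau/(1+\tau^2)$. This is invariant under $\tau\mapsto1/\tau$. Computing the characteristic function of this sum by rows and by columns, we find that the measures
$$\mathsf m_{ij}(I)=\operatorname{Tr}_{\mathcal K_i}\big(1_I(\mathsf K)e^{-2\pi\tau H}\big)$$
satisfy $\mathsf m_{ij}=\mathsf m_{ji}$.

Let $K_i$ be the value of $\mathsf K$ on $\psi_0\in\mathcal K_i$. By Corollary 7, $\mathsf m_{ij}(\mathbb R\setminus\{K_i\})\to0$ as $j\to\infty$, whereas $\mathsf m_{ji}(\{K_j\})\ge1$. So all $K_i$ equal one number $K$. For $I=\mathbb R\setminus\{K\}$, the same corollary gives $\mathsf m_{i+1,i+1}(I)\le e^{-1}\mathsf m_{ii}(I)$. These numbers stay bounded as $i\to-\infty$, so they vanish. We identify $K$ in Step 5.

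**Step 4. The vectors $U^n\psi_m$.** We now have
$$[S(f)(t),S(g)]=-2\mathrm iK\sum_kk\hat f_k\hat g_{-k}\sin kt.\tag{5.3}$$
Let $\rho$ be smooth and real, of mean $1$, and supported in a short arc. Choose $f_\rho$ with $f_\rho'=\rho-1$ and $x+f_\rho(x)\in2\pi\mathbb Z$ off the arc. Then $U_\rho=Ue^{\mathrm iS(f_\rho)}$ is supported in the arc.

Take $g$ supported in a disjoint arc and $t$ small. Both $U_\rho$ (by locality) and $e^{\mathrm iS(f_\rho)}$ (by (5.3)) commute with $e^{\mathrm iS(g)}(t)$. Hence $U$ commutes with all oscillators.

For $\rho,\rho'$ with disjoint arcs, (5.3) gives $[S(f_\rho)(t),S(f_{\rho'})]=2\mathrm iKt$. So by locality, for small $t$ and a fixed sign,
$$U(t)U=e^{\pm2\mathrm iKt}UU(t).\tag{5.4}$$
Consequently $X=U^{-1}U(t)$ satisfies $[X(s),X^*]=0$ for small $s$. Take the expectation in $\psi_m$ and differentiate at $s=0$. The mean excitation energies of $X\psi_m$ and $X^*\psi_m$ add up to $0$, so $X\psi_m\in\mathbb C\psi_m$. Thus $U\psi_m$ is an eigenvector of $H$.

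By (5.4), so is every $U^n\psi_m$, and the energies have second difference $\pm2K$. They are even in $n$, by complex conjugation, and bounded below. So they equal $\gamma m^2+Kn^2-\frac1{12}$. Since $U\psi_0$ has momentum $\pi$, it is orthogonal to $\psi_0$, and therefore $K>0$.

**Step 5. There are no other modules.** Consider the torus of Step 3 with $\tau$ large. Let $T_\varphi$ be $T$ with an extra weight $e^{\mathrm i\varphi s_e/L_i}$ on each horizontal edge. It is Hermitian. Let $Z_\varphi$ be the limit of $\operatorname{Tr}T_\varphi^{L_j}$. Then $Z_\varphi=\sum_me^{\mathrm im\varphi}Z^{(m)}$, where $Z^{(m)}$ is the contribution of sector $m$ of the column transfer matrix. The following estimates are uniform in $i$.

For a large fixed $\tau$ we have $\operatorname{Tr}(T_\varphi/t_0)^{L_j}\le\operatorname{Tr}(T/t_0)^{L_j}\le\frac32$. So all eigenvalues of $T_\varphi/t_0$ but one contribute $O(e^{-\epsilon\tau})$ as $\tau\to\infty$:
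$$e^{-\pi\tau/6}Z_\varphi=e^{-\tau e(\varphi)}+O(e^{-\epsilon\tau}).$$

To find $e(\varphi)$, let the twist depend smoothly on the row and have mean zero. Let it equal $\varphi$ and $-\varphi$ on two long stretches, joined by fixed profiles. By rows, the normalized partition function is $C_1e^{-\tau e(\varphi)}+O(e^{-\epsilon\tau})$. By columns, it is given by the characteristic function of an average of some $S(g)$ with $\hat g_0=0$. By (5.2) it is asymptotic to $C_2e^{-K\tau\varphi^2/2\pi}$, with $C_2>0$. Hence $e(\varphi)=K\varphi^2/2\pi$ for $|\varphi|\le\varphi_0$, where $\varphi_0>0$ is fixed.

By the modular transformation of $\prod_k(1-e^{-2\pi k/\tau})$, each single Fock module contributes $(1+o(1))\tau^{-1}e^{\pi\tau/6}$ to its $Z^{(m)}$. The inequality $Z_0-Z_\varphi\ge(1-\cos\varphi)Z^{(1)}$, at a large fixed $\tau$, now gives $e(\varphi)\ge\epsilon$ for $\varphi_0\le|\varphi|\le\pi$. By Fourier inversion,
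$$e^{-\pi\tau/6}Z^{(m)}=(2K\tau)^{-1/2}e^{-\pi m^2/2K\tau}+O(e^{-\epsilon\tau}).$$

Keep $j=0$ and let $i\to-\infty$. By Poisson summation, the modules of Step 4 contribute $(2K\tau)^{-1/2}e^{-2\pi\gamma m^2/\tau}+O(e^{-\epsilon\tau})$ to the left side. The difference is $O(\tau^{-3/2})$, which leaves no room for another module. Comparing the two expressions then gives $K=1/4\gamma$. $\square$

## 6. The scaling limit of a monomer

For $q=\pm1$, let $V_q(x):\mathcal F_{m,0}\to\mathcal F_{m+q,0}$ be the shift $\psi_m\mapsto\psi_{m+q}$ times
$$\exp\Big(\frac q{2K}\sum_{k>0}\frac{e^{\mathrm ikx}a_{-k}+e^{-\mathrm ikx}\bar a_{-k}}k\Big)\exp\Big(-\frac q{2K}\sum_{k>0}\frac{e^{-\mathrm ikx}a_k+e^{\mathrm ikx}\bar a_k}k\Big).$$

**Theorem 9.** *Let $A_L=\langle\psi_1,S_0^+\psi_0\rangle$. Then $A_{L'}/A_L\to\lambda^{-\gamma}$ if $L'/L\to\lambda$. In Theorem 8, the operator $T^rS_x^\pm T^{r'}/A_L$ converges in norm when $r/L$ and $r'/L$ have positive limits and $r,r'$ and the site have fixed parities. The limit of $S^\pm_x/A_L$ preserves $n$, and for $n=0$ it is $V_{\pm1}(x)$.*

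*Proof.* **Step 1. A chessboard estimate** (in the manner of [17]). Let $W_j^4$ be the partition function, normalized by $\kappa$, of the torus $(4j+2)\times4j$ with four evenly spaced monomers of alternating charges. On a vertical ring of length $4jn$, let $X_{j,n}$ be the transfer operator of $2j+1$ columns, whose middle column carries $2n$ evenly spaced alternating monomers. Write $X_j=X_{j,1}$, so that $\|X_j\|_2=W_j^2$ in the Hilbert–Schmidt norm.

Computing by rows and using $\operatorname{Tr}B^n\le(\operatorname{Tr}B)^n$ for $B\ge0$, we get $\|X_{j,n}\|_2\le W_j^{2n}$. Computing by columns, for $j\le L/4$,
$$\|T^jS_0^+T^j\|^{2n}\le\operatorname{Tr}(S_0^+T^{2j}S_0^-T^{2j})^n\le\|X_{j,n}\|_2\,Z(2L-4j-2,4jn)^{1/2}.$$
Letting $n\to\infty$,
$$\|T^jS^+_0T^j\|\le CW_j.\tag{6.1}$$
Take $L=4j$ and $r=2j$ in Lemma 4(b). The left side there is at least $L^{-2}\|T^jS_1\psi_0\|^2\ge\epsilon L^{-2}$. Hence $W_j\ge\epsilon/j$.

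Fix $\beta$ with $1<\beta<K+\gamma$. Note that $K+\gamma<\min(\frac54,1+\gamma)$. Call $j$ a *record* if $j^\beta W_j\ge i^\beta W_i$ for all $i\le j$. There are infinitely many records.

**Step 2. The limit at a record.** Let $j\to\infty$ through records, with $L/j\to\ell>4$. Let $P_\Lambda$ be the projection onto $N\le\Lambda$. The operator $O=S_0^+/W_j$ satisfies
$$\|P_\Lambda OP_\Lambda\|\le C\Lambda^\beta.\tag{6.2}$$
For $\Lambda\le\epsilon L$ this follows from (6.1) with $\lceil j/\Lambda\rceil$ in place of $j$. For larger $\Lambda$ it follows from $W_j\ge\epsilon/j$. So along a subsequence $O$ converges to a form on $\bigcap_k\operatorname{Dom}N^k$.

Let $B$ be $S(g)$ or $U_\rho$, supported away from $0$. Average $B(t)$ against a smooth function with small support. The result maps each eigenvector to a sequence converging in every norm $\|N^k\cdot\|$. So locality passes to the limit: $O$ commutes with $B(t)$ for small $t$.

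Put $a_0=\frac m2-Kn$ and $\bar a_0=\frac m2+Kn$. The derivative of $U_\rho(t)U_\rho^{-1}$ at $t=0$ is $-\mathrm i\sum_k\hat\rho_k(a_k-\bar a_{-k})$ plus a scalar. Consequently $\sum_{k\in\mathbb Z}e^{-\mathrm ikx}[a_k,O]$ is supported at $0$, and the matrix elements of $[a_k,O]$ are polynomials in $k$. They are $O(|k|^{1/2+\beta})$ by (6.2), so they have degree at most $1$. The same holds for $\bar a_k$.

Let $O_r$ be the part of $O$ that raises $n$ by $r$. It satisfies (6.2), and
$$[a_k,O_r]=(\tfrac12-Kr)O_r+kO_r',\qquad[\bar a_k,O_r]=(\tfrac12+Kr)O_r+kO_r''.$$
Call a form *primary* if it obeys these relations without the terms linear in $k$. On each module, such a form is a multiple of a normally ordered exponential of the oscillators. If the multiple is nonzero, the image $\phi$ of the vacuum has $\|e^{-tN}\phi\|\asymp t^{-\gamma-Kr^2}$ as $t\to0$. So a nonzero primary form cannot satisfy (6.2) with an exponent below $\gamma+Kr^2$.

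Solve the first relation for $O'_r$ and average over $\Lambda<k\le2\Lambda$. For these $k$ we have $a_kP_\Lambda=0$ and $\|P_\Lambda\sum c_ka_k\|^2=K\sum k|c_k|^2$. So $O'_r$ satisfies (6.2) with exponent $\beta-1<\gamma$. By the Jacobi identity, its commutators with $a_k$ and $\bar a_k$ are polynomials in $k$, now of degree $0$. Hence $O'_r$ is primary, and so it is zero. Likewise $O''_r=0$. Thus $O_r$ is primary, and it vanishes for $r\ne0$ because $\beta<\gamma+K$.

On $\mathcal F_{m,n}$, the form $O$ is therefore $\alpha_{m,n}$ times the exponential in $V_1(0)$. Since $O$ commutes with $U_\rho$, the modulus $|\alpha_{m,n}|$ does not depend on $n$. Also $\alpha_{m,0}\ge0$.

Apply locality to time averages of $S_0^+/W_j$ and $S^-_\pi/W_j$, and take the expectation in $\psi_m$. As the averaging intervals shrink, the two orderings give $2^{-2\gamma}\alpha_{m,0}^2$ and $2^{-2\gamma}\alpha_{m-1,0}^2$. So all $|\alpha_{m,n}|$ equal
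$$\alpha(\ell)=\lim A_L/W_j.$$

**Step 3. The limit is not zero.** Pass to a subsequence of records that works for all integers $\ell>4$. Let $i/j\to\rho\in(0,1]$. Computing one partition function by rows and by columns gives
$$\operatorname{Tr}(S_0^+T^{2i}S_0^-T^{2i})=\operatorname{Tr}(X_iT^{L-2i-1}).\tag{6.3}$$
Divide by $W_j^2$, and put $t=4\pi\rho/\ell$. By Step 2, the left side tends to
$$\alpha(\ell)^2\sum_{m,n}e^{-t(\gamma m^2+\gamma(m+1)^2+2Kn^2-1/6)}\prod_{k>0}\frac{\exp\big(4\gamma/k(e^{kt}+1)\big)}{(1-e^{-2kt})^2}.$$
As $\ell\to\infty$, this equals
$$(C_*+o(1))\,\alpha(\ell)^2(\ell/\rho)^{2\gamma}e^{\pi\ell/24\rho},\tag{6.4}$$
where $C_*>0$ depends only on $\gamma$.

Since $\|X_i\|_2\le C_\rho W_j^2$, the right side tends, along a further subsequence, to an absolutely convergent series
$$e^{\pi\ell/24\rho}\sum_eb_e(\rho)e^{-\pi e\ell/2\rho}.\tag{6.5}$$
Here $e$ runs over the excitation energies in $\mathcal K$, which lie in $\{0\}\cup[\gamma,\infty)$.

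We claim that this series is not zero for $i=j$. Remove $\lceil j/2\rceil$ columns from each side of $X_j$. Computing by rows, the remaining operator has Hilbert–Schmidt norm at most $CW_{\lfloor j/2\rfloor}^2\le CW_j^2$. So $X_j/W_j^2$ converges in that norm to some $X\ne0$.

The entries of $X_j$ in the arrow basis are nonnegative. Hence $|\langle\phi,X\phi'\rangle|\le\langle\psi_m,X\psi_m\rangle$ for vectors $\phi,\phi'$ of the form $U^ne^{\mathrm iS(f)}\psi_m$. These span sector $m$, so $\langle\psi_m,X\psi_m\rangle>0$ for some $m$. Every sector contributes a nonnegative amount to (6.3), and the claim follows.

Compare (6.4) and (6.5). If $e(\rho)$ is the least $e$ with $b_e(\rho)\ne0$, then $e(\rho)/\rho$ does not depend on $\rho$. A small $\rho$ forces it to be $0$. So $\langle\psi_0,X\psi_0\rangle>0$. As the subsequence was arbitrary, $\langle\psi_0,X_j\psi_0\rangle\ge\epsilon W_j^2$ for all large records.

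Now (6.3) with $i=j$ shows, for large real $\ell$ and $L/j\to\ell$, that
$$C_*A_L^2\,\ell^{2\gamma}=e^{-\pi/12}\langle\psi_0,X_j\psi_0\rangle\,(1+\text{error}),\tag{6.6}$$
where the error tends to $0$ as first $j\to\infty$ through records and then $\ell\to\infty$.

**Step 4. Records occur at all scales.** By (6.1) and (6.6),
$$W_{\lfloor L/4\rfloor}\ge\epsilon A_L\ge\epsilon'\ell^{-\gamma}W_j,$$
with $\epsilon'$ independent of $\ell$. As $\gamma<\beta$, a large fixed $\ell$ shows that consecutive large records have bounded ratio. So for any sequence $L\to\infty$ we can choose records $j$ with $L/j$ bounded and as large as we please. Then (6.6) gives the claim on $A_{L'}/A_L$, and shows that $A_L\asymp W_j$. Step 2 and translation covariance give the rest. $\square$

## 7. Auxiliary estimates for the boundary

Put $\bar T=T/t_0$.

**Lemma 10.** (a) *For $0\le w\le1$ and $\delta>0$, there is $C$ such that $\|\bar T^r\Pi F_w\|\le C\langle\psi_0,F_w\rangle$ for all $r\ge\delta L$.*

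(b) *For the flat boundary without monomers, $\hat f_0=0$ and $0<y\le1$, we have $\limsup_{L\to\infty}\mathbb E|S_y(f)|^2\le C_f\,y^\epsilon$.*

*Proof.* We use the spin and percolation representation of the model; see [25][20].

**Step 1. Positive association.** Color the faces like a chessboard, with the face inside each boundary pair white. Let $h$ be the height function, with steps $\pm1$ and even on black faces, and put $\sigma=(-1)^{\lfloor h/2\rfloor}$. The weight of a vertex is
$$1_{\text{black agree}}+1_{\text{white agree}}\big(1_{\text{black differ}}+(c-1)1_{\text{black agree}}\big).$$
Call the bond between its two black faces *open* if the first term is chosen. Otherwise its two white faces are tied together. An open bond has the sign of its black faces.

Sum over the white spins and use Euler's formula. An open bond now has weight $2$, a closed bond between equal spins has weight $c-1$, and each open cluster avoiding the boundary has weight $2$. On a finite cylinder this description is correct up to a factor $2$, according to whether an open path joins the two ends. For infinite cylinders it is exact. The weight $w\le1$ is a ferromagnetic coupling between black boundary spins.

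Given the black spins, the positive and negative open bonds are independent FK-Ising configurations on the sets $E^\pm$ of bonds joining two spins $\pm$. The black spins have weight proportional to $\mathcal Z(E^+)\mathcal Z(E^-)$, times the boundary coupling. Here $\mathcal Z(E)=\sum_\xi\prod_{uv\in E}(c+\xi_u\xi_v)$, and $\xi$ runs over Ising configurations equal to $1$ on the boundary.

By Griffiths' inequalities, $\log\mathcal Z$ is increasing and supermodular. So the black spins satisfy the FKG lattice condition. As the FK measures are positively associated and increase with $E^\pm$, the triple (black spins, positive bonds, minus the negative bonds) is positively associated. The same proof applies if some spins and bonds are fixed.

We use the following result of [12], valid for $1\le c\le2$. In a domain containing the box $\Lambda_{2n}$, with bounded boundary heights and $n$ large, a circuit of height at least $4$ surrounds $\Lambda_n$ in $\Lambda_{2n}$ with probability at least $\epsilon$.

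A white path from height at most $1$ to height at least $3$ crosses a negative open bond. By positive association, the worst exterior for negative circuits is a positive open circuit. Together with the symmetry between the signs, this gives:

$(*)$ *Whatever the configuration outside $\Lambda_{4n}$, an open circuit of prescribed sign in $\Lambda_{4n}$ surrounds $\Lambda_{n/2}$ with probability at least $\epsilon$.*

**Step 2. Proof of** (a). Let $4\mid r$ and $r\ge\delta L$. Write $\langle D,\bar T^rD\rangle=Z_++Z_-$, according as the black spins at the two ends agree or differ.

Suppose both ends are positive. By $(*)$ and positive association, a chain of negative circuits separates them with probability at least $\epsilon$. On this event, use the representation with the colors exchanged, and flip the tied black clusters that meet the top. This is a weight-preserving injection, so $Z_-\ge\epsilon Z_+$.

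A full row of open bonds cuts the two-sided cylinder into two halves with flat boundary. A positive and a negative such row are negatively correlated, which says that $Z_-\le\frac12\langle\psi_0,D\rangle^2$. This proves (a) for $w=0$, and shows that $Z_-\asymp\langle\psi_0,D\rangle^2$.

Now put $F_w$ at both ends. The events that all black spins are positive at the bottom, and that all are negative at the top, are negatively correlated. Hence
$$Z_-\|\bar T^{r/2}\Pi F_w\|^2\le C\langle D,\bar T^rF_w\rangle^2\le C\|\bar T^{r/4}D\|^2\,\|\bar T^{3r/4}\Pi F_w\|^2.$$
With Corollary 7, we get for all $r\ge L$
$$\|\bar T^{r/2}\Pi F_w\|\le C\langle\psi_0,F_w\rangle+Ce^{-r/4L}\|\bar T^{r/2}\Pi F_w\|.$$
This gives (a) for large $r/L$. Finitely many applications of the preceding inequality give it for all $r\ge\delta L$.

**Step 3. Proof of** (b). Let $h=0$ on the black boundary faces. Given the black spins and the bonds, the tied white clusters $\mathcal C$ carry independent fair signs, and $h(z)=\sum\sigma_{\mathcal C}\,n_{\mathcal C}(z)$ with $|n_{\mathcal C}|\le2$. The coefficient $n_{\mathcal C}(z)$ vanishes unless $\mathcal C$ contains $z$, or surrounds $z$ between two open circuits of opposite signs. Here "surrounds" means "separates from the boundary".

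Let $z,z'$ be faces of row $r\le L$, at distance $d$. Let $\Gamma_0$ be the boundary. Let $\Gamma_{i+1}$ be the outermost open circuit inside $\Gamma_i$ that has the opposite sign and surrounds both faces. Let $J$ be the last index. Then $|\mathbb Eh(z)h(z')|$ is at most $4\,\mathbb EJ$, plus four times the probability that some white cluster surrounds or contains both faces.

The law inside $\Gamma_i$ is the two-sided cylinder measure, conditioned on the bonds outside being open with the sign of $\Gamma_i$. So circuits of that sign are at least as likely as in the two-sided cylinder, where $(*)$ applies.

Put $\rho_i=\operatorname{dist}(z,\Gamma_i)$, and let $d$ exceed a large constant. With probability at least $\epsilon$, a shortest segment from $z$ to $\Gamma_i$ is covered by the interiors of such circuits, each of diameter at most $\frac12\max(\rho_i,d)$. The circuit $\Gamma_{i+1}$ must cross the segment, so it is trapped in one of them. Thus either $J=i$, or $d\le\rho_i/2$ and $\rho_{i+1}\le\rho_i/2$. Hence $\mathbb EJ\le C(1+\log^+(r/d))$. For $d\ge r$, the same argument gives $\mathbb E(J\mid J\ge1)\le C$.

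For $d\gg r$, a single positive circuit of diameter less than $d/2$ around the initial segment makes both terms of our bound vanish. There are $\epsilon\log(d/r)$ scales at which to apply $(*)$.

Altogether $|\mathbb Eh(z)h(z')|\le C(r/d)^\epsilon$. Since $h$ is Lipschitz, we also get $\mathbb Eh(z)^2\le C\log L$, which covers bounded $d$. Summation by parts gives (b). $\square$

## 8. Proofs of Theorems 1 and 2

It suffices to argue along a subsequence as in Theorem 8. Whenever $\bar T^r\Pi F_w/\langle\psi_0,F_w\rangle$ is bounded for $r\ge\delta L$, for each $\delta$, we may assume that the coefficients of $\Pi F_w/\langle\psi_0,F_w\rangle$ converge. We denote the component of the limit in $\mathcal F_{0,0}$ by $\mathsf F_w$. Then $e^{-tH}\mathsf F_w\in\mathcal K$ for all $t>0$.

**Proposition 11.** *For $w$ as in Theorem 3,*
$$\mathsf F_w=\exp\Big(\sum_{k>0}\frac{a_{-k}\bar a_{-k}}{Kk}\Big)\psi_0.\tag{8.1}$$

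*Proof.* By Lemma 10(a), $\mathsf F_0$ exists. Let $\phi=e^{-t'H}e^{\mathrm iS(g)}\psi_0$, and let $f$ be real with mean zero. By Lemma 10(b),
$$|\langle\phi,(e^{\mathrm i\lambda S(f)}-1)e^{-tH}\mathsf F_0\rangle|\le C|\lambda|t^\epsilon.$$
Divide by $\lambda$, and let $\lambda\to0$ and then $t\to0$. The vectors $e^{\mathrm iS(g)}\psi_0$ span $\mathcal F_{0,0}$, so we obtain the Dirichlet condition
$$(a_k+\bar a_{-k})\mathsf F_0=0\qquad(k\ne0).$$

By Lemma 6, the operators $Q_0/q(v)$ are uniformly bounded. They commute with every $T(u)$, and they and their adjoints fix $\psi_0$. Let $\mathsf Q$ be a limit. By Theorem 3(c) and the ice rule,
$$\big[\,Q_0S_k\mp S_kQ_0,\ T(u)\big]\big/q(v)\to0\qquad\text{as }u\to\pm\mathrm i\infty,$$
uniformly in $L$. By Lemma 5(c), $\mathsf Q$ commutes with one of the families $a_k$, $\bar a_k$ and anticommutes with the other.

By Theorem 3(a), $\mathsf F_w$ exists and equals $\mathsf Q\mathsf F_0$. Therefore $(a_k-\bar a_{-k})\mathsf F_w=0$ for all $k\ne0$. With $\langle\psi_0,\mathsf F_w\rangle=1$, this gives (8.1). $\square$

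*Proof of Theorem 1.* Let $w$ be as in Theorem 3. Express $\omega_w$ through transfer matrices. By Theorem 9,
$$\frac{\omega_w}{A_L^n}\to\langle\psi_0,\mathsf V_n\cdots\mathsf V_1\mathsf F_w\rangle,\qquad\mathsf V_i=e^{y_iH}V_{q_i}(x_i)e^{-y_iH}.\tag{8.2}$$
Put $\xi_i=e^{\mathrm iz_i}$, and order the product normally. For each pair $i<j$, this gives the factor $|1-\xi_j/\xi_i|^{2\gamma q_iq_j}$. By neutrality, the energies $\gamma m^2$ give the factor $e^{\gamma q_iq_j(y_j-y_i)}$. The product of these two is $d(z_i,z_j)^{2\gamma q_iq_j}$.

By (8.1), the remaining annihilation operators give
$$\prod_{i,j}|1-\bar\xi_i\xi_j|^{-\gamma q_iq_j}=\prod_{i,j}d(z_i,\bar z_j)^{-\gamma q_iq_j},$$
again by neutrality.

So (2.1) holds on an arc of values of $w$ in the right half-plane. By Lemma 4(c), the functions $\omega_w/A_L^n$ are then locally bounded in that half-plane. By Vitali's theorem, (2.1) holds throughout it.

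For $\omega_b$, the same computation applies with $\psi_0$ in place of $\mathsf F_w$, and only the factors $d^{2\gamma qq'}$ for pairs of charges remain. For the $2n$ charges of the theorem, the result is the square of the right side of (2.1). $\square$

*Proof of Theorem 2.* For $0<w\le1$, the limit $\mathsf F_w$ exists by Lemma 10(a), and so (8.2) holds. By Theorem 1, $\mathsf F_w$ has the same pairing as the right side of (8.1) with each vector
$$\exp\Big(\frac1{2K}\sum_{k>0}\frac{p_ka_{-k}+\bar p_k\bar a_{-k}}k\Big)\psi_0,\qquad p_k=\sum_iq_i\xi_i^k.$$
By continuity the moduli $|\xi_i|$ may coincide, and we may drop neutrality by sending some $\xi_i$ to $0$.

Scaling the $\xi_i$ separates the energy levels. At each level the two pairings are polynomials in finitely many $p_k$ and $\bar p_k$. These power sums fill an open set, so the polynomials agree. Hence (8.1) holds for $0<w\le1$.

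Now insert finitely many operators $e^{\mathrm iS(f)}$ into the transfer matrix expression. By Theorem 8(c), the joint characteristic function of the $S_y(f)$ converges to a ratio of Fock space expectations of exponentials of oscillators. It is therefore Gaussian. The commutators $[a_k,V_q(x)]=[\bar a_{-k},V_q(x)]=\frac q2e^{\mathrm ikx}V_q(x)$ and $[a_k,a_{-k}]=Kk$ give the first terms of (2.2) and (2.3). The relation $a_k\mathsf F_w=\bar a_{-k}\mathsf F_w$ gives the image terms. $\square$
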